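\documentclass[english]{article}
\usepackage{babel,amsmath,amsfonts,amssymb,latexsym}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\tX}{\widetilde X}
\newcommand{\bX}{\overline X}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\End}{{\rm End}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{nr}[equation]{}
\newenvironment{abs}{\begin{nr}\rm}{\end{nr}}
\newenvironment{theorem}{\begin{nr}{\bf Theorem.}}{\end{nr}}
\newenvironment{proposition}{\begin{nr}{\bf Proposition.}}{\end{nr}}
\newenvironment{lemma}{\begin{nr}{\bf Lemma.}}{\end{nr}}
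\newenvironment{proof}{\noindent{\em Proof}.}{\hfill$\Box$\medskip}
\newenvironment{proofof}[1]{\noindent{\em Proof of #1}.}{\hfill$\Box$\medskip}

\begin{document}

\title{Developing maps that omit a hyperplane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

By a theorem of Gunning and Kra (\cite{Gu}, \cite{Kr}), the developing map of a projective structure on a compact Riemann surface of genus at least two is either surjective or a covering of a domain on which the holonomy acts discontinuously. The second case is rich: it includes the Schottky and the quasi--Fuchsian uniformizations. We show that in higher dimensions nothing of this is left except the ball, even if one allows branching and arbitrary singularities along a divisor.

Let $X$ be a quasi--projective manifold with universal cover $\tX$. A holomorphic map $f\colon\tX\to Y$ will be called a {\em developing map} if it is a submersion somewhere and is equivariant for a homomorphism $\pi_1(X)\to{\rm Aut}(Y)$. The image $\Gamma$ of this homomorphism is the {\em holonomy}. Nothing is assumed about $f$ at infinity. A subgroup of $\PGL_{n+1}(\C)$ is {\em strongly irreducible} if no subgroup of finite index preserves a proper projective subspace.

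\medskip
\noindent{\bf Theorem A.} {\em Let $X$ be a quasi--projective manifold and $f\colon\tX\to\PP^n$, $n\ge2$, a developing map with strongly irreducible holonomy $\Gamma$. Then either
\begin{enumerate}
\item $f(\tX)$ meets every hyperplane, or
\item in suitable coordinates $f(\tX)$ lies in the unit ball, and $\Gamma$ is a lattice or a dense subgroup of ${\rm PU}(n,1)$.
\end{enumerate}}

\noindent The same phenomenon occurs for every action of a semisimple group. By a {\em symmetric domain} in a compact Hermitian symmetric space we mean its noncompact dual in a Borel embedding (see \ref{flag}).

\medskip
\noindent{\bf Theorem B.} {\em Let a connected semisimple complex group $G$ act on a projective manifold $Y$. Let $X$ be quasi--projective and $f\colon\tX\to Y$ a developing map whose holonomy $\Gamma$ is Zariski dense in $G$. Assume that $f(\tX)$ misses a hypersurface which is not $G$--invariant. Then there is an equivariant dominant rational map
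\[(p_1,\dots,p_k)\colon Y\dashrightarrow Z_1\times\dots\times Z_k,\qquad k\ge1,\]
holomorphic along $f(\tX)$, where the $Z_i$ are irreducible compact Hermitian symmetric spaces. Whenever $\dim Z_i\ge2$, the map $p_i\circ f$ takes its values in a $\Gamma$--invariant symmetric domain. If $G$ is simple and adjoint of rank at least two and $\Gamma$ is discrete, then $\Gamma$ is a lattice in a real form of Hermitian type.}

\medskip
The motivation is the uniformization problem behind the note \cite{JR1} of Jahnke and Radloff: which algebraic manifolds can be built from open pieces of $\PP^n$ by projective transformations? In the compact case this was answered by Kobayashi and Ochiai for K\"ahler--Einstein manifolds (\cite{KO}) and by Jahnke and Radloff for projective manifolds (\cite{JR2}). Their work, together with the uniqueness of the projective structure on a compact ball quotient (\cite{MY}, \cite{Kl}), covers Theorem~A when $X$ is compact and $f$ is \'etale. For open varieties no list of projective structures can exist, since a general rational section of any flat bundle of rank $n+1$ on an $n$--fold defines one on a Zariski open set. What one can ask for is a list of the domains which uniformize an open variety.

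\medskip
\noindent{\bf Corollary.} {\em Let $Z$ be a flag manifold of dimension $n\ge2$ such that $G={\rm Aut}^0(Z)$ is simple. Let $\Gamma\subset{\rm Aut}(Z)$ act freely and properly discontinuously on a domain $\Omega_0\subset Z$, with quasi--projective quotient. Assume one of the following:
\begin{enumerate}
\item the closure of $\Omega_0$ misses an ample hypersurface, for example $\Omega_0$ is a bounded domain in $\C^n\subset\PP^n$;
\item $\Omega_0$ misses an ample hypersurface and $\Gamma\cap G$ is Zariski dense in $G$;
\item $Z=\PP^n$, $\Gamma$ is strongly irreducible, and $\Omega_0\subset\C^n$ or $n=2$.
\end{enumerate}
Then $Z$ is Hermitian symmetric, $\Omega_0$ is the complement of a closed analytic subset in a symmetric domain, and $\Gamma$ is a lattice.}

\medskip
\noindent In dimension one, every finitely generated torsion free Kleinian group with an invariant component gives a quasi--projective quotient, by Ahlfors' finiteness theorem. In any dimension, every projective manifold has a Zariski open subset covered by a bounded domain (\cite{Gr}). By the Corollary, for $n\ge2$ the deck transformations can be projective only if the manifold is birational to a ball quotient.

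Complex Kleinian groups with compact quotient were classified in $\PP^2$ by Cano and Seade (\cite{CS}), and Zhao treated groups of birational transformations of surfaces (\cite{Zh}). Zhao attributes the classification problem to Yau, Bogomolov and Cantat, and remarks that he knows no interesting example with a noncompact quasi--projective quotient. Other characterizations of symmetric domains put conditions on the boundary, such as convexity, smoothness or semialgebraicity (\cite{Fr}, \cite{Zi1}, \cite{LW}, \cite{OA}). We need no such condition and no compactness; in exchange the deck transformations must be algebraic.

Some irreducibility is needed in Theorem~A, as tori and the Kuga families of \cite{JR2} show. Dense holonomy occurs for hypergeometric functions (\cite{DM}). We do not know whether the assumption $\Omega_0\subset\C^n$ can be dropped from 3.) for $n\ge3$.

The proof starts from the fact that one omitted hyperplane produces a large family of them. This family controls $f$ at infinity and forces it to be algebraic (section~2). It also shows that $f$ degenerates only along divisors which the minimal model program contracts. We can then use Simpson's method of uniformization (\cite{Si}, see also \cite{GKPT}, \cite{De}), with the required Chern class identity supplied by the flat connection (section~3).

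\section{Flag manifolds and filtered bundles}

This section collects the results that we use. For notation see \ref{notation}.

\begin{abs}\label{flag}
{\bf Symmetric domains.} Let $G$ be simple and adjoint and $Z=G/P$. There is a grading $\g=\bigoplus\g_j$ such that $\p=\g_{\ge0}$ and $\g_{-1}$ generates $\g_{<0}$. If $\g=\g_{-1}\oplus\g_0\oplus\g_1$, then $Z$ is an irreducible Hermitian symmetric space and $G={\rm Aut}^0(Z)$. In this case consider a connected real form with Cartan involution $(-1)^j$. Its orbit through the base point is open. These orbits and their translates are the {\em symmetric domains} in $Z$. Each is bounded and convex in a big cell, so it is the interior of its closure. We use two facts.
\begin{enumerate}
\item (\cite{Wo}) A connected real form has finitely many orbits on any flag manifold. Every open orbit contains an orbit of a maximal compact subgroup which is a complex submanifold.
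\item (\cite{Oc}) Let $Z\ne\PP^n$ be irreducible Hermitian symmetric. A biholomorphism between domains in $Z$ which preserves the cones of highest weight vectors in the tangent spaces extends to an automorphism of $Z$.
\end{enumerate}
\end{abs}

\begin{abs}\label{thick}
{\bf Thick sets of hyperplanes.} Let $V$ be a Hermitian vector space and $\Gamma\subset\PGL(V)$. Call a compact $\Gamma$--invariant set $\Lambda\subset\PP(V^*)$ {\em thick} if it is the support of a probability measure $\nu$ with
\[\Phi(z):=\int\log\frac{|\ell(z)|}{|\ell|}\,d\nu(\ell)\ \ge\ \log|z|-C\qquad\mbox{for all }z\in V\setminus0.\]
Such a set spans $V^*$. We put
\[\delta(z)=\min_{\ell\in\Lambda}\frac{|\ell(z)|}{|\ell|\,|z|},\qquad U=\{\delta>0\}\subset\PP(V).\]
Suppose that $\Gamma$ is finitely generated and strongly irreducible, and that the closure of $\C\cdot\Gamma$ in $\End(V^*)$ contains an operator of rank one. The random walk given by a finite symmetric generating set then has a unique stationary measure on $\PP(V^*)$. Its support, the {\em limit set}, lies in every nonempty closed invariant set. It is thick by Guivarc'h's regularity theorem (\cite{BQ}, Theorem~14.1).
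\end{abs}

\begin{abs}\label{filt}
{\bf Filtered bundles.} Let $E$ be an algebraic vector bundle on $X=\bX\setminus D$. A {\em filtration} of $E$ assigns to each component $D_i$ an order function on rational sections of the form
\[{\rm ord}_i\big(\textstyle\sum u_je_j\big)=\min_j\,({\rm ord}_{D_i}u_j+a_j),\]
for some rational frame $e_j$ and real numbers $a_j$. The sections with ${\rm ord}_i\ge-\beta_i$ for all $i$ form a reflexive sheaf $E_\beta$ on $\bX$. These sheaves make up a saturated reflexive filtered sheaf in the sense of \cite{Mo1}. The class $c_1(E)$ is the sum of all prime divisors of $\bX$, weighted by the orders of a rational section of $\det E$. A Hermitian norm is {\em adapted} if the Gram matrix of the $|q|^{-a_j}e_j$ and its inverse have slow growth. Subbundles, quotients and tensor constructions inherit filtrations and adapted norms.

On a surface the Chern character is (\cite{IS}, \cite{Ta})
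\begin{equation}\label{ISf}
\ch(E)=\frac{\int e^{-\sum\beta_iD_i}\,\ch(E_\beta)\,d\beta}{\int e^{-\sum\beta_iD_i}\,d\beta},\qquad 0\le\beta_i\le1 .
\end{equation}
In dimension $n$, the number $\ch_2(E)\cdot L^{n-2}$ is computed on a general complete intersection surface.

A flat bundle whose local monodromies have eigenvalues of modulus one carries Deligne's algebraic structure, and a filtration to which flat norms are adapted. The connection is logarithmic on each $E_\beta$. This filtered bundle has $c_1=0$ and $\ch_2\cdot L^{n-2}=0$. Indeed, by \cite{EV}, Appendix~B, the upper integrand in (\ref{ISf}) is the trace of $\exp(-\sum({\rm Res}_i+\beta_i)D_i)$, and each eigenvalue of ${\rm Res}_i+\beta_i$ runs once through $[0,1)$ as $\beta_i$ does.
\end{abs}

\begin{nr}\label{moch}
{\bf Theorem [Mochizuki].} Let $L$ be ample on $\bX$. Let $E$ be a filtered bundle with $c_1(E)=0$, and $\theta$ a Higgs field which is logarithmic on each $E_\beta$. If $(E,\theta)$ is $L$--stable, then $\ch_2(E)\cdot L^{n-2}\le0$. In case of equality, $(E,\theta)$ has an adapted pluriharmonic metric, unique up to a constant factor.
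\end{nr}

\noindent See \cite{Mo1}, Theorems~1.4 and 1.7 and Remark~1.6. The norm estimates behind our use of the word adapted are in \cite{Mo2}.

\begin{abs}\label{mmp}
{\bf Semistability.} Let $\dim\bX=n$ and let $K_{\bX}+D$ be big. For $\varepsilon=1/k$ small, the pair $(\bX,(1-\varepsilon)D)$ has a minimal model with semiample log canonical divisor (\cite{BCHM}). Let $\pi\colon X'\to\bX$ be any smooth projective model dominating it, and $N$ the pull--back of this divisor to $X'$. Then $v=N^n$ tends to the volume of $K_{\bX}+D$ as $\varepsilon\to0$. We have $N^{n-1}\cdot B=0$ if the prime divisor $B$ is $\pi$--exceptional or comes from the stable base locus of $K_{\bX}+(1-\varepsilon)D$. With respect to $\alpha=\pi_*N^{n-1}$ the slopes of $T_{\bX}(-\log D)$ satisfy
\begin{equation}\label{slopes}
-\frac vn-C\varepsilon\ \le\ \mu_{\min}\ \le\ \mu_{\max}\ \le\ -\frac vn,
\end{equation}
with $C$ independent of $\varepsilon$. The upper bound holds because the logarithmic tangent sheaf is contained in the orbifold tangent sheaf of the minimal model, which is semistable of slope $-v/n$ by \cite{GT}, Theorem~C. The lower bound follows, since the total degree is $-v-\varepsilon D\cdot\alpha$. Here $D\cdot\alpha\le H^n$ for any ample $H$ such that $H-D$ and $H-K_{\bX}-D$ are ample.
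\end{abs}

\begin{abs}\label{notation}
{\bf Notation and conventions.} Manifolds are connected, $\PP(V)$ is the space of lines, and $c,C$ are positive constants that may change from line to line. We write $X=\bX\setminus D$ with $\bX$ smooth and projective and $D$ a simple normal crossing divisor, and $\omega_P$ is a K\"ahler form of Poincar\'e type on $X$.

Near a smooth point of $D$ we use coordinates $(q,w)$ with $D=\{q=0\}$ and $q=e^{2\pi i\tau}$, $\im\tau>-1$. Multivalued objects are measured on the strip $0\le{\rm Re}\,\tau\le1$. A function has {\em slow growth} if it is $O(|q|^{-\eta})$ for all $\eta>0$, locally uniformly in $w$, along a dense Zariski open subset of $D$. If $u$ is plurisubharmonic (psh) and $e^u$ has slow growth, then $u$ extends to a psh function across $D$.

A map $f$ to $\PP(V)$ is {\em nondegenerate} if its image lies in no hyperplane. It {\em omits} the form $\ell\in V^*$ if $\ell(f)$ has no zero.
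\end{abs}

\section{Omitted hyperplanes}

The first aim of this section is to pass from one omitted hyperplane to a thick set of them.

\begin{theorem}\label{limit}
Let $G$ be connected and semisimple, $W$ a $G$--module, and $f\colon\tX\to\PP(W^*)$ a nondegenerate holomorphic map, equivariant for a homomorphism whose image $\Gamma$ is Zariski dense in the image of $G$. Assume that $f$ omits a form which is not $G$--invariant. Then $W$ has a nontrivial irreducible submodule $V^*$ such that
\begin{enumerate}
\item $\Gamma$ has a limit set $\Lambda\subset\PP(V^*)$ as in \ref{thick}; it lies in the closed $G$--orbit and consists of omitted forms,
\item the induced map $\tX\to\PP(V)$ takes its values in the closed $G$--orbit.
\end{enumerate}
\end{theorem}

\noindent That $X$ is algebraic enters through the following lemma.

\begin{lemma}\label{liou}
Let $u\not\equiv-\infty$ be psh and bounded above on $\tX$. Then there are $\gamma_k\in\pi_1(X)$ with $u\circ\gamma_k\to\sup u$ in $L^1_{\rm loc}$.
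\end{lemma}

\begin{proof}
The upper regularization of $\sup_\gamma u\circ\gamma$ descends to $X$ and extends to $\bX$. So it is the constant $\sup u$. It agrees with the supremum almost everywhere, so $u(\gamma_kx_0)\to\sup u$ for some $x_0$ and $\gamma_k$. A subsequence of $u\circ\gamma_k$ converges in $L^1_{\rm loc}$ to a psh function. This function attains its maximum $\sup u$ at $x_0$ and is therefore constant.
\end{proof}

\begin{proofof}{Theorem~\ref{limit}}
1.) Replace $\Gamma$ by its preimage in $G$, and $W$ by a submodule of least dimension containing a non--invariant omitted form $s$. Then the orbit of any such form spans $W$. Let $\cS$ be the closure of $\C\cdot\Gamma$ in $\End(W)$. By Hurwitz's theorem, an element of this semigroup maps an omitted form to an omitted form or to zero.

If $\Gamma$ is bounded in $\End(W)$, let $A$ be the identity. Otherwise $\cS$ has nonzero elements vanishing on $W^G$, and we let $A$ be one of least rank among these. In both cases, any nonzero $BA$ with $B\in\cS$ has the same kernel as $A$. Moreover $E=\im A$ contains a non--invariant omitted form $t=A\gamma s$.

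Let $K\subset\PP(\End\,E)$ be the closure of the set of nonzero operators $AB|_E$, $B\in\cS$. It is nonempty, because $\Gamma$ spans a semisimple algebra containing $A$. If $[k]\in K$, then $kA$ is a nonzero element of $\cS$ which vanishes on $\ker A$, so $k$ is invertible by the choice of $A$. Thus $K$ is a compact semigroup in $\PGL(E)$, hence a compact group. It preserves the omitted forms in $E$. Its Zariski closure is that of $\{[Ag|_E]:g\in G\}$, which is irreducible.

We claim that $K$ fixes $[t]$. If not, the orbit $K[t]$ is infinite, since its Zariski closure is irreducible. Then some circle subgroup moves $[t]$. We obtain omitted forms
\[t_\vartheta=\sum_{j\in J}e^{ij\vartheta}At_j,\qquad\vartheta\in\R,\]
where $J\subset{\mathbb Z}$ is finite, $|J|\ge2$, and the $At_j$ are linearly independent. Consider
\[u=\frac12\log\sum_j|(At_j)(f)|^2-\frac1{2\pi}\int_0^{2\pi}\log|t_\vartheta(f)|\,d\vartheta .\]
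The second term is pluriharmonic in a local lift of $f$, so $u$ is psh. It is bounded, because the Mahler measure of a polynomial of bounded degree is comparable to its norm. By Lemma~\ref{liou}, $dd^c(u\circ\gamma_k)\to0$ for some $\gamma_k$. After scaling and passing to a subsequence, $\gamma_k^{-1}A$ tends to a nonzero $B\in\cS$, which again has the same kernel as $A$. In the limit, the map $[(Bt_j)(f)]_{j\in J}$ is constant. But the $Bt_j$ are independent and $f$ is nondegenerate. This contradiction proves the claim.

Hence $Agt\in\C t$ for all $g\in G$, and $A$ has rank one. As $A$ preserves every submodule, $t$ lies in an irreducible one. By minimality $W=V^*$ is irreducible. Now \ref{thick} applies, and both the closed orbit and the set of omitted forms are closed and invariant.

2.) Let $F$ be a homogeneous polynomial of degree $d$ vanishing on the closed orbit $Z\subset\PP(V)$, and suppose $F(f)\not\equiv0$. The function $\log|F(f)|-d\,\Phi(f)$ is psh and bounded above. Apply Lemma~\ref{liou}, and let $A'\ne0$ be a limit of multiples of the $\gamma_k$ in $\End(V)$. We get
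\[|F(A'z)|\ge c\,|A'z|^d\qquad\mbox{for all $[z]$ in the closure of $f(\tX)$.}\]
Limits of multiples of elements of $\Gamma$ preserve the cone over $Z$. One of them, the transpose of $A$, has rank one. Its image is a point of $Z$ in the closure of $f(\tX)$. Some $\Gamma$--translate $[z]$ of this point has $A'z\ne0$. Since $F(A'z)=0$, this is a contradiction.
\end{proofof}

For the rest of this section $\Lambda$ is any thick set for a group $\Gamma\subset\PGL(V)$. Put $\kappa(\gamma)=\|\gamma\|\,\|\gamma^{-1}\|$. Part 3.) below is a quantitative form of a familiar properness argument, compare \cite{Zi2}.

\begin{lemma}\label{U}
\begin{enumerate}
\item A holomorphic map $g$ from a simply connected manifold to $U$ has a holomorphic lift $\hat g$ to $V$ with $\Phi(\hat g)=0$, hence with $1\le|\hat g|\le C$. The Kobayashi metric of $U$ dominates a multiple of the Fubini--Study metric.
\item The components of $U$ are Stein, and $\psi=\log|z|-\Phi(z)$ is a bounded potential of the Fubini--Study form on $U$.
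\item For $z\in U$ and $\gamma$ in the closure of $\Gamma$,
\[\delta(\gamma z)\ge\frac{\delta(z)}{\kappa(\gamma)},\qquad\kappa(\gamma)\le\frac{C}{\delta(z)\,\delta(\gamma z)}.\]
In particular the closure of $\Gamma$ acts properly on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the cone over $U$ the function $\Phi$ is pluriharmonic. This gives the lift, and Cauchy's estimate gives the rest of 1.). Adding $\max_\ell(\Phi(z)-\log|\ell(z)|)$ to $\psi$, with $\ell$ running over the unit forms in $\Lambda$, gives a strictly psh exhaustion. This proves 2.).

For $\ell\in\Lambda$ we have $|\ell(\gamma z)|\ge\delta(z)\,|\ell\circ\gamma|\,|z|$, which gives the first inequality in 3.). Since $\Lambda$ spans $V^*$, it also gives $\delta(z)\|\gamma\|\le C|\gamma z|/|z|$. Multiply this by the same inequality for $\gamma^{-1}$ and $\gamma z$.
\end{proof}

\begin{proposition}\label{boundary}
Let $f\colon\tX\to U$ be holomorphic, nondegenerate and equivariant with holonomy $\Gamma$. Near a smooth point of $D$ write $f(\tau+1,w)=Tf(\tau,w)$ with $T\in{\rm SL}(V)$. Then:
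\begin{enumerate}
\item the eigenvalues of $T$ have modulus one;
\item $\delta(f(\tau,w))\ge c\,(2+|\tau|)^{-C}$ for $\im\tau\ge0$, locally uniformly in $w$;
\item if $T$ is scalar, then $f$ extends holomorphically to $q=0$, with values in $U$;
\item if $T=e^{2\pi i\Xi}$, then $e^{-2\pi i\tau\Xi}f$ is a meromorphic map in $(q,w)$ along $q=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\hat f$ be the lift from Lemma~\ref{U}.

1.) Suppose not, and let $\lambda\in V^*$ be an eigenvector for an eigenvalue of $T$ of least modulus. Choose $w$ and a compact interval $I\subset\R$ on which neither $\lambda(\hat f)$ nor the component of $\hat f$ belonging to the eigenvalues of largest modulus vanishes. Then $|\lambda(\hat f)|\le Ce^{-ck}$ on $I+k$ for $k\ge0$. But a nonzero bounded holomorphic function $g$ on $\im\tau>-1$ satisfies $\int_\R\log|g(x)|\,(1+x^2)^{-1}dx>-\infty$. This is a contradiction.

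2.) For unit forms $\ell\in\Lambda$ let $h_\ell=C_0-\log|\ell(\hat f(\cdot,w))|$, with $C_0$ so large that these harmonic functions are positive. By 1.), $\kappa(T^k)$ grows polynomially. So Lemma~\ref{U} gives $h_\ell(x)\le C\log(2+|x|)$ on $\R$, uniformly in $\ell$ and locally uniformly in $w$. By the Herglotz representation,
\[h_\ell(\tau)=c_\ell\im\tau+(\mbox{Poisson integral of }h_\ell|_\R),\qquad c_\ell\ge0 .\]
The Poisson integral is at most $C\log(2+|\tau|)$. It is continuous in $\ell$ by dominated convergence, and hence so is $c_\ell$. Now $\int h_\ell\,d\nu=C_0$, because $\Phi(\hat f)=0$. Therefore $\int c_\ell\,d\nu=0$, and $c_\ell$ vanishes on the support $\Lambda$ of $\nu$.

3.) By 2.), the quotients $\ell(f)/\ell'(f)$ with $\ell,\ell'\in\Lambda$ are bounded by a power of $|\log|q||$. So they and their inverses extend holomorphically.

4.) The map $g=e^{-2\pi i\tau\Xi}f$ is single valued in $(q,w)$. Fix $w$ and a linear form $\lambda$. By 1.) the eigenvalues of $\Xi$ are real. So $\lambda(e^{-2\pi i\tau\Xi}\hat f)$ becomes bounded after multiplication by $q^m(\tau+2i)^{-m}$ for large $m$. Unless it vanishes identically, its zeros satisfy the Blaschke condition
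\[\sum\frac{1+\im\tau}{1+|\tau|^2}<\infty .\]
The zero set is periodic, and each string $\tau+{\mathbb Z}$ with $\im\tau\ge0$ contributes at least a fixed positive amount to the sum. Hence each nonconstant quotient of coordinates of $g(\cdot,w)$ takes every value only finitely often near $q=0$. By Picard's theorem it is meromorphic there. This holds for all $w$, so Levi's extension theorem applies.
\end{proof}

\begin{lemma}\label{proper}
In the same situation, let $\Gamma$ be discrete and torsion free, and let $f$ be a developing map to an invariant projective submanifold $Z\subset\PP(V)$. Let $\Omega$ be the component of $Z\cap U$ containing its image, and $M=\Omega/\Gamma$. Let $X^+\supset X$ be the complement of those components of $D$ which have nontrivial monodromy. Then $f$ induces a proper surjective holomorphic map $\varphi\colon X^+\to M$.
\end{lemma}

\begin{proof}
By Lemma~\ref{U}, $M$ is a Kobayashi hyperbolic manifold. The map extends to $X^+$ by Proposition~\ref{boundary} and Hartogs' theorem, applied to the quotients $\ell(f)/\ell'(f)$. Suppose that $x_k\in X^+$ tends to a point of a remaining component $D_i$ while $\varphi(x_k)$ converges in $M$. There are loops through $x_k$ around $D_i$ whose Kobayashi lengths tend to zero. For large $k$ their images lie in a contractible subset of $M$. Then $D_i$ has trivial monodromy, which is false. So $\varphi$ is proper. Its image is analytic and has an interior point.
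\end{proof}

\section{Discrete holonomy}

The main result of this section does not need Zariski density.

\begin{theorem}\label{discrete}
Let $G$ be simple and adjoint, and let $Z=G/P\subset\PP(V)$ be the closed orbit of an irreducible projective representation, with $n=\dim Z\ge2$. Let $\Gamma\subset G$ be discrete, with a thick set $\Lambda$. Assume that there is a developing map $f\colon\tX\to Z\cap U$ with holonomy $\Gamma$. Then $Z$ is Hermitian symmetric, the component $\Omega$ of $Z\cap U$ containing $f(\tX)$ is a symmetric domain, and $\Gamma$ is a lattice in its automorphism group.
\end{theorem}

The proof occupies the whole section. By Selberg's lemma we may pass to a finite cover of $X$ and assume that $\Gamma$ is torsion free. By the Lefschetz theorem we may pass to a general linear section and assume that $\dim X=n$. Replacing $X$ by $X^+$, we get a proper generically finite map $\varphi\colon X\to M=\Omega/\Gamma$.

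\begin{lemma}\label{degone}
We may assume that $\varphi$ is proper and bimeromorphic, that every component of $D$ has nontrivial monodromy, and that $K_{\bX}+D$ is big.
\end{lemma}

\begin{proof}
Let ${\cal H}$ be the Hilbert space of square integrable holomorphic $n$--forms on $\Omega$. By Lemma~\ref{U} and H\"ormander's estimate with the bounded weight $\psi$, such forms take arbitrary values at any two points. For $\sigma\in{\cal H}$ and $m\ge2$ the Poincar\'e series
\[\Theta_m(\sigma)=\sum_{\gamma\in\Gamma}(\gamma^*\sigma)^m\in H^0(M,mK_M)\]
satisfies $\int_M|\Theta_m(\sigma)|^{2/m}\le\|\sigma\|^2$. Since $\varphi$ has finite degree, its pull--back to $X$ is integrable in the same sense. It is therefore a section of $mK_{\bX}+(m-1)D$.

The power sums of an absolutely summable sequence determine its nonzero terms. In particular some $\xi=\Theta_a(\sigma_0)$ is nonzero. Let ${\cal K}\subset\C(X)$ be the field generated by all $\varphi^*(\Theta_{am}(\sigma)/\xi^m)$. Choose a Zariski open set $X_0\subset X$, on which $\varphi$ is \'etale and $\varphi^*\xi$ has no zero, and a smooth surjection $r\colon X_0\to X_1$ onto a quasi--projective manifold with function field ${\cal K}$. The generators of ${\cal K}$ are regular on $X_0$, so they are constant on every fiber of $r$.

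Let $z,z'\in\Omega$ correspond to two points of one fiber. The sequences $(\gamma^*\sigma)^a/\xi$ at $z$ and at $z'$ have the same power sums. So for each $\sigma$, either $\sigma(z)=0$, or $(\sigma^a/\xi)(z)=(\sigma^a/\xi)(\gamma z')$ for some $\gamma$. These conditions cover ${\cal H}$ by countably many closed linear subspaces. By Baire's theorem one of them is all of ${\cal H}$, which forces $z=\gamma z'$ for some $\gamma$.

Hence $\varphi=\varphi_1\circ r$ with $\varphi_1\colon X_1\to M$ holomorphic, and $\dim X_1=n$. The map $\varphi_1$ is injective on a Zariski open set, because the generators of ${\cal K}$ come from $M$. Its holonomy is still $\Gamma$. Replace $X$ by $X_1^+$. Then $\varphi$ is proper of degree one, and quotients of logarithmic pluricanonical forms generate $\C(X)$.
\end{proof}

Let $\g_X$ be the flat adjoint bundle on $X$. By Proposition~\ref{boundary} it has the filtration described in \ref{filt}, and $f$ is an algebraic section of the associated bundle with fiber $Z$. So every $P$--invariant subspace of $\g$ defines an algebraic subbundle of $\g_X$. All the resulting subquotients are filtered bundles. They are pull--backs of homogeneous bundles on $Z$. Since $Z$ is compact, the pull--back of any metric on such a bundle is adapted. Hence equivariant maps between tensor constructions on them respect the filtrations.

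In particular $\cT=f^*T_Z$ is filtered. Give $T_{\bX}(-\log D)$ the trivial filtration. The map
\[df\colon T_{\bX}(-\log D)\longrightarrow\cT\]
is bounded by Lemma~\ref{U}, so it does not decrease orders. Let $R$ be the effective $\R$--divisor on $\bX$ formed by the orders of $\det(df)$. On $X$ it is the ramification divisor of $\varphi$. Along every prime divisor outside $R$, the map $df$ is an isomorphism of filtered bundles.

\begin{lemma}\label{base}
For small rational $\varepsilon>0$, the support of $R$ lies in the stable base locus of $K_{\bX}+(1-\varepsilon)D$.
\end{lemma}

\begin{proof}
Let $s$ be a section of $m(K_{\bX}+D)$ vanishing on $D$. Then $\int_X|s|^{2/m}$ is finite. Since $\varphi$ is a modification, $s$ descends to $M$, and we lift it to $\Omega$.

For $z\in\Omega$ let $B\subset Z$ be the ball of radius $c\,\delta(z)$ around $z$. For small $c$ it lies in $\Omega$, and $\delta\ge\delta(z)/2$ on $B$. If $\gamma B$ meets $B$, then $\kappa(\gamma)\le C\delta(z)^{-2}$ by Lemma~\ref{U}. The Haar measure of $\{\kappa\le t\}$ grows polynomially and $\Gamma$ is discrete. So the fibers of $B\to M$ have at most $C\delta(z)^{-C}$ points. The mean value inequality on $B$ now gives
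\[|s|^{2/m}\le C\,\delta^{-C}\,{\rm vol}_Z\qquad\mbox{on }\Omega,\]
where ${\rm vol}_Z$ is the Fubini--Study volume form. Pull this back by $f$. By Proposition~\ref{boundary}, $\delta(f)^{-C}$ has slow growth. Therefore ${\rm div}(s)\ge mR$.

For $m$ divisible enough, every divisor in $|m(K_{\bX}+(1-\varepsilon)D)|$ is thus at least $m(R-\varepsilon D)$. Take $\varepsilon$ smaller than all nonzero coefficients of $R$.
\end{proof}

Choose $\varepsilon$ small, and take $\pi\colon X'\to\bX$, $N$ and $v$ as in \ref{mmp}. We may assume that the exceptional locus of $\pi$ and the preimage of $D\cup R$ together form a simple normal crossing divisor $D'$. Put $X^\circ=X'\setminus D'$. Then
\begin{equation}\label{codim}
X^\circ\simeq M\setminus\Sigma,\qquad\Sigma\subset M\mbox{ analytic of codimension at least }2.
\end{equation}
We regard our filtered bundles on $(X',D')$ and put $\deg=c_1\cdot N^{n-1}$. Subsheaves are always saturated and carry the induced filtration. By Lemma~\ref{base}, only the divisors of $\bX$ outside $R$ contribute to degrees. So a subsheaf of $\cT$, $\cT^*$ or $\End\,\cT$ has the same degree as the corresponding subsheaf built from $T_{\bX}(-\log D)$. In particular (\ref{slopes}) holds for $\cT$.

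\begin{lemma}
We have $\g=\g_{-1}\oplus\g_0\oplus\g_1$.
\end{lemma}

\begin{proof}
The composition factors of the $P$--module $\g/\p$ define subquotients of $\cT$. On each factor the center of $\g_0$ acts by a weight $\lambda$. The slope of the subquotient is a linear function of $\lambda$, because a rational linear relation between weights gives an equivariant isomorphism between products of powers of the determinants.

The factors in $\g_{-1}$ are submodules of $\g/\p$. So their slopes are at most $-v/n$. A weight of $\g_{-j}$ is a sum of $j$ weights of $\g_{-1}$, so it gives slope at most $-jv/n$. If $\g_{-2}\ne0$, then $\deg\cT\le-v-v/n$. For small $\varepsilon$ this contradicts (\ref{slopes}).
\end{proof}

Let $\cG=\cG^{-1}\oplus\cG^0\oplus\cG^1$ be the graded bundle of the flag in $\g_X$ given by $\g_1\subset\p\subset\g$. It is a filtered bundle of Lie algebras, with
\[\cG^{-1}=\cT,\qquad\cG^0\subset\End\,\cT,\qquad\cG^1=\cT^*.\]
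The flat connection induces on $\cG$ the logarithmic Higgs field $\theta=\ad\circ df$.

\begin{lemma}\label{stable}
The Higgs bundle $(\cG,\theta)$ has an adapted pluriharmonic metric $h$ on $X^\circ$, unique up to a constant factor.
\end{lemma}

\begin{proof}
By (\ref{slopes}), subsheaves of $\cG^j$ have slope at most $jv/n+C\varepsilon$. For $j=0$ we use here that $\mu_{\max}$ with respect to a movable class is additive in tensor products (\cite{GKP}).

Let $\cE\subset\cG$ be a nonzero proper $\theta$--invariant subsheaf. The images of $\cE\cap\cG^{\ge j}$ in $\cG^j$ form a graded invariant subsheaf of the same rank, whose saturation has at least the same degree. So assume $\cE$ graded. Its general fiber is a graded subspace $E\subset\g$ which is stable under $\ad\,\g_{-1}$.

Take a Hermitian product on $\g$ invariant under a compact form compatible with the grading. Let $e_i$ be the operators $\ad$ of an orthonormal basis of $\g_{-1}$. Then $\sum[e_i^*,e_i]$ comes from the center of $\g_0$, and it acts on $\g_j$ as $cj$ with $c>0$. If $\Pi$ is the orthogonal projection onto $E$, then
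\[c\,(\dim E_1-\dim E_{-1})=\sum{\rm tr}\,(\Pi[e_i^*,e_i])=-\sum\|\Pi e_i(1-\Pi)\|^2 .\]
If this were zero, $E$ would be stable under all $e_i$ and $e_i^*$, hence an ideal. So $\dim E_{-1}>\dim E_1$. For $\varepsilon$ small it follows that
\[\deg\cE\le-\frac vn+C\varepsilon\dim\g\le-\frac v{2n}.\]
Fix such an $\varepsilon$, and let $H$ be ample on $X'$. The degrees of subsheaves of $\cG$ with respect to the classes $N^iH^{n-1-i}$ are bounded above. Also $c_1(\cG)=c_1(\g_X)=0$. Hence $(\cG,\theta)$ is stable with respect to $L=N+tH$ for small rational $t>0$.

Restrict to a general complete intersection surface for $L$. For each $\beta$, the sheaf $\cG_\beta$ is the reflexive hull of the torsion free graded sheaf of $(\g_X)_\beta$. So both have the same rank and $c_1$, and $\ch_2(\cG_\beta)\ge\ch_2((\g_X)_\beta)$. By (\ref{ISf}),
\[\ch_2(\cG)\cdot L^{n-2}\ge\ch_2(\g_X)\cdot L^{n-2}=0 .\]
Now Theorem~\ref{moch} applies.
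\end{proof}

\begin{abs}\label{period}
{\bf A second developing map.} The automorphism of $\cG$ given by $e^{ij\vartheta}$ on $\cG^j$ multiplies $\theta$ by a unit scalar. By uniqueness it preserves $h$, so the $\cG^j$ are orthogonal. Let $\nabla'=\partial_h+\bar\partial+\theta+\theta^\dagger$ be the associated flat connection. It preserves the Hermitian form $Q=\sum(-1)^jh|_{\cG^j}$.

The bracket is a holomorphic section $b$ of the harmonic bundle ${\rm Hom}(\cG\otimes\cG,\cG)$, and $\theta b=0$ by the Jacobi identity. So $\log|b|$ is psh, and
\[\partial\bar\partial|b|^2(e,\bar e)=|\partial_{h,e}b|^2+|\theta(e)^\dagger b|^2\]
for tangent vectors $e$. Since $b$ respects the filtrations, $|b|$ has slow growth and is therefore constant. Thus $\partial_hb=0$ and $\theta^\dagger b=0$. This means that the bracket is $\nabla'$--flat, and that the adjoints of the elements of $\ad\,\cG^{-1}$ are derivations. They make up $\ad\,\cG^1$, so $\ad\,\cG$ is closed under adjoints.

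The $h$--skew elements of $\ad\,\cG$ therefore form a compact real form. The $Q$--skew elements form a $\nabla'$--flat real form with Cartan involution $(-1)^j$. Identify the $\nabla'$--flat sections over $\tX^\circ$ with $\g$. The subbundle $\cG^0\oplus\cG^1$ is holomorphic for $\nabla'$, and it defines an equivariant holomorphic map
\[f'\colon\tX^\circ\longrightarrow\DD'\subset Z\]
to a symmetric domain $\DD'$ of this real form. Both $f^*T_Z$ and $f'^*T_Z$ are identified with $\cG^{-1}$. Under this identification $df'=df$, since both differentials are given by $\theta$.

So $f$ and $f'$ are \'etale, and locally $f'=g\circ f$ for a biholomorphism $g$ between domains in $Z$. At each point $dg$ is induced by an isomorphism of graded Lie algebras. Moreover the pull--back $\omega$ under $f'$ of the invariant metric of $\DD'$ is a constant multiple of $h|_{\cG^{-1}}$. Indeed, by Schur's lemma the flat form $Q$ is a constant multiple of the Hermitian form given by the Killing form and the real structure.
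\end{abs}

\begin{lemma}\label{rigid}
The map $g$ extends to an automorphism of $Z$.
\end{lemma}

\begin{proof}
If $Z\ne\PP^n$, this is Ochiai's theorem quoted in \ref{flag}. Let $Z=\PP^n$, so that $\DD'$ is a ball. The trace free part of $(dg)^{-1}d^2g$, computed in affine coordinates, is the Schwarzian of $g$. It defines a holomorphic section $S$ of $S^2T^*\otimes T$ on $X^\circ$. As $n\ge2$, the map $g$ is projective if and only if $S=0$. On a compact ball quotient such tensors vanish (\cite{MY}, \cite{Kl}). We adapt the idea of integrating along complex geodesics, which goes back to Mok, to the possibly incomplete metric $\omega$.

1.) {\em Growth.} Let $x$ be near a general point of $D'$ and $z=f(x)$. By (\ref{codim}), $g$ continues to the ball of radius $c\,\delta(z)$ around $z$ with an analytic set of codimension at least two removed, since this set is simply connected. So it continues to the whole ball. We may normalize $g(z)=0$ in the unit ball. Cauchy's estimate gives
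\[|S|_\omega(x)\le C\,\delta(z)^{-2}\,\|dg(z)^{-1}\|^2 .\]
Both $\omega$ and the Fubini--Study norm are adapted norms on $\cT$. With Proposition~\ref{boundary} it follows that $|S|_\omega$ has slow growth.

By the Schwarz lemma $\omega\le C\omega_P$. If $S\ne0$, then $dd^c\log|S|_\omega\ge-C\omega_P$. After adding a multiple of a local potential of $\omega_P$, the function $\log|S|_\omega$ becomes psh and extends across $D'$. Let $\zeta=-\log|s_{D'}|^2\ge2$, where $s_{D'}$ is an equation of $D'$. We conclude that on all of $X^\circ$
\begin{equation}\label{loglog}
\log(1+|S|^2_\omega)\le C\log\zeta .
\end{equation}

2.) {\em Integration.} For a unit tangent vector $e$ let $a(e)$ be the component of $S$ in $S^2(e^\perp)^*\otimes\C e$. Along the complex geodesic tangent to $e$, the splitting $T=\C e\oplus e^\perp$ is parallel. The curvature is scalar on $e^\perp$ and twice as large on $\C e$. So $a$ is a holomorphic section of a flat unitary bundle along this geodesic.

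On the unit sphere bundle let $\Delta$ be the Laplacian along complex geodesics. It is the sum of the squares of the horizontal lifts of $e$ and $ie$. These fields preserve the Liouville measure, so $\Delta$ is symmetric. The function $u=\log(1+|a|^2)$ satisfies
\[\Delta u\ge c\,\frac{|\nabla_ea|^2}{(1+|a|^2)^2}.\]
Let $\chi_t=\chi(\zeta/t)$, where $\chi\ge0$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\chi_t$ has compact support and
\[\pm dd^c\chi_t\le C\,(t^{-2}d\zeta\wedge d^c\zeta+t^{-1}\omega_P).\]
In local coordinates one sees that $\int_{\zeta\le2t}d\zeta\wedge d^c\zeta\wedge\omega_P^{n-1}=O(t)$. Averaging over the spheres and using (\ref{loglog}), we get
\[\int\chi_t\,\Delta u=\int u\,\Delta\chi_t\le C\log t\int_{\zeta\le2t}\Big(\frac{d\zeta\wedge d^c\zeta}{t^2}+\frac{\omega_P}t\Big)\wedge\omega_P^{n-1}=O\Big(\frac{\log t}t\Big).\]
Hence $\Delta u=0$. This says that
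\begin{equation}\label{nabla}
\langle(\nabla_eS)(y,y),e\rangle=0\qquad\mbox{for all orthonormal pairs }e,y .
\end{equation}

3.) {\em Conclusion.} Condition (\ref{nabla}) places $\nabla^{1,0}S$ in a parallel complex subbundle. So we may differentiate it in the direction $\bar y$. Since $S$ is holomorphic, $\nabla_{\bar y}\nabla_eS$ is the result of letting the curvature operator of the pair $(e,\bar y)$ act on $S$. This operator is a nonzero multiple of $\langle\,\cdot\,,y\rangle e$. We obtain
\[\langle S(y,y),y\rangle=2\,\langle S(e,y),e\rangle .\]
Sum over an orthonormal basis $e$ of $y^\perp$. As $S$ is trace free, $(n+1)\langle S(y,y),y\rangle=0$ for all $y$. By polarization $S=0$.
\end{proof}

\begin{proofof}{Theorem~\ref{discrete}}
By Lemma~\ref{rigid} and analytic continuation, $f'=g\circ f$ with $g\in{\rm Aut}(Z)$. The symmetric domain $\DD=g^{-1}\DD'$ is $\Gamma$--invariant. By (\ref{codim}) it contains a dense subset of $\Omega$, so $\Omega\subset\DD$.

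The manifold $\DD/\Gamma$ is hyperbolic and all components of $D$ have nontrivial monodromy. As in Lemma~\ref{proper}, the map $X\to\DD/\Gamma$ is therefore proper and surjective. Hence $\Omega=\DD$. By the Schwarz lemma the volume of $\DD/\Gamma$ is at most $C\int_X\omega_P^n$, which is finite.
\end{proofof}

\section{Classification}

It remains to treat holonomy groups which are not discrete, and to assemble the results.

\begin{proposition}\label{simple}
Let $G$ be simple and adjoint, $Z=G/P$ with $\dim Z\ge2$, and $f\colon\tX\to Z$ a developing map with Zariski dense holonomy $\Gamma$. Assume that $f(\tX)$ misses an ample hypersurface. Embed $Z$ by its linear system, and let $\Lambda$ be the limit set. Then $Z$ is Hermitian symmetric, and $f(\tX)$ lies in a component $\Omega$ of $Z\cap U$ which is a symmetric domain. Either $\Gamma$ is a lattice, or its closure contains ${\rm Aut}^0(\Omega)$.
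\end{proposition}

\begin{proof}
The linear system is irreducible by the Borel--Weil theorem. So Theorem~\ref{limit} shows that $\Lambda$ exists and is omitted by $f$. If $\Gamma$ is discrete, apply Theorem~\ref{discrete}.

Otherwise the closure $H$ of $\Gamma$ has a Lie algebra $\h\ne0$. The subspaces $\h\cap i\h$ and $\h+i\h$ are $\Gamma$--invariant, hence ideals. We have $\h\ne\g$, since $H$ preserves $Z\cap U$. So $\h$ is a real form. By \ref{flag}, $\Omega$ contains an open $H^0$--orbit, and in it a complex orbit of a maximal compact subgroup $K$. As $\Omega$ is Stein, this orbit is a point. All stabilizers in $\Omega$ are compact by Lemma~\ref{U}. So the open orbit is the symmetric space $H^0/K$ with an invariant complex structure, and it is a symmetric domain in $Z$. Any other orbit in $\Omega$ has at least the same dimension and is open too. Since $\Omega$ is connected, it is a single orbit.
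\end{proof}

\begin{proofof}{Theorem~B}
We may assume $G$ simply connected. The line bundle of the omitted hypersurface is then $G$--linearized. Let $W$ be its space of sections. The induced map $\tX\to\PP(W^*)$ is holomorphic. It is nondegenerate, because $f(\tX)$ has an interior point.

Theorem~\ref{limit} gives a submodule $V^*\subset W$. The equivariant rational map $p\colon Y\dashrightarrow\PP(V)$ is holomorphic along $f(\tX)$ and sends it into the closed orbit $Z$. So $p$ is a dominant map to $Z$. Write $V=V_1\otimes\dots\otimes V_k$ and $Z=Z_1\times\dots\times Z_k$, according to the simple factors of $G$ which act nontrivially. The forms in $\Lambda$ lie in the closed orbit, so they are products $\ell_1\otimes\dots\otimes\ell_k$. Hence $p_i\circ f$ omits $\ell_i$. Either $Z_i=\PP^1$, or Proposition~\ref{simple} applies to $p_i\circ f$.
\end{proofof}

\begin{proofof}{Theorem~A}
Assume that $f$ omits a hyperplane. The identity component $G$ of the Zariski closure of $\Gamma$ acts irreducibly, so it is semisimple. Apply Theorem~\ref{limit} on the finite cover of $X$ belonging to $\Gamma'=\Gamma\cap G$. The closed orbit contains $f(\tX)$, so it is all of $\PP^n$, and $G$ is simple. By Proposition~\ref{simple}, $\Omega$ is a ball. The group $\Gamma$ normalizes $\Gamma'$. So it preserves the limit set of $\Gamma'$, and hence $\Omega$.
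\end{proofof}

\begin{proofof}{the Corollary}
Let $X=\Omega_0/\Gamma'$, where $\Gamma'\subset\Gamma\cap G$ is torsion free and of finite index. Let $f\colon\tX\to\Omega_0$ be the covering map. We first show that $\Omega_0$ lies in a symmetric domain $\Omega$ which is a component of $Z\cap U$ for a thick set, and that $\Gamma'$ is a lattice.

In case 1.) the set of omitted forms in the given linear system has interior points. The closure $\Lambda$ of its interior is invariant, and it consists of omitted forms by Hurwitz's theorem. It is thick: take for $\nu$ the normalized volume on the interior. So Theorem~\ref{discrete} applies. Case 2.) is covered by Proposition~\ref{simple}. Case 3.) with $\Omega_0\subset\C^n$ is covered by the proof of Theorem~A.

Now let $Z=\PP^2$ and let $\Gamma$ be strongly irreducible. We show that $\Omega_0$ misses a line; compare \cite{BCN}. The group is infinite and discrete. In a divergent sequence, one of the two ratios of consecutive singular values is unbounded. Passing to inverses if necessary, we find $\gamma_k\in\Gamma$ tending to an operator of rank one. Let the line $H$ be its kernel and the point $o$ its image. Suppose $x\in H\cap\Omega_0$. Take a line $l\ne H$ through $x$, and a disc $B\subset l\cap\Omega_0$ around $x$ which is disjoint from all its nontrivial translates. Then $\gamma_k(l\setminus B)$ tends to $o$, and we may assume that $\gamma_kl$ tends to a line $l_\infty$. By strong irreducibility there is $g\in\Gamma$ with $go\notin l_\infty$ and $o\notin gl_\infty$. The intersection point of $\gamma_kl$ and $g\gamma_kl$ stays away from $o$ and $go$. For large $k$ it therefore lies in $\gamma_kB\cap g\gamma_kB$. This is impossible, because $g\ne1$. So $\Omega_0$ misses $H$.

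In all cases, Lemma~\ref{proper} extends the open embedding $X\subset M=\Omega/\Gamma'$ to a proper surjective map $\varphi\colon X^+\to M$ of degree one. Its fibers are connected, so $M\setminus X=\varphi(X^+\setminus X)$. This set is analytic by Remmert's theorem. Hence $\Omega\setminus\Omega_0$ is analytic. Finally, $\Omega$ is the interior of the closure of $\Omega_0$. It is therefore preserved by all of $\Gamma$, and $\Gamma$ is a lattice.
\end{proofof}

\end{document}
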